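\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\PxP}{\mathbb{C}P^1 \times \mathbb{C}P^1}
\newcommand{\Blk}{\mathbb{C}P^2\# k\overline{\mathbb{C}P^2}}
\newcommand{\BlI}{\mathbb{C}P^2\# \overline{\mathbb{C}P^2}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
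\newtheorem{qu}[thm]{Question}
\newtheorem{clm}[thm]{Claim}

\title{Lagrangian pinwheels in del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which collections of Lagrangian pinwheels $L_{p,q}$ embed
disjointly in a del Pezzo surface with its monotone symplectic form. The
collections of types $(p,q)$ that occur are exactly those found at distinct
corners of the almost toric base diagrams produced by mutations. They are also
exactly the collections of Wahl singularities on del Pezzo degenerations of the
surface. For $\CP^2$ this is a theorem of Evans--Smith. We prove it for all ten
del Pezzo surfaces, and for the Milnor fibres of all T-singularities that are
not Du Val. In particular, a del Pezzo surface of degree $d$ contains at most
$12-d$ disjoint pinwheels.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction} \label{sec: intro}

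For coprime integers $0<q<p$, the \emph{Lagrangian pinwheel} $L_{p,q}$ is the
skeleton of the rational homology ball $B_{p,q}$, the Milnor fibre of the Wahl
singularity $\frac{1}{p^2}(1,pq-1)$. It is a disk whose boundary wraps $p$ times
around a circle, and $L_{2,1}$ is $\RP^2$. A symplectic $4$-manifold contains
$L_{p,q}$ if and only if it contains a neighbourhood of the skeleton of
$B_{p,q}$ \cite{Kh,ES}.

By a \emph{del Pezzo surface} we mean a closed symplectic $4$-manifold $X$ with
$[\omega]=c_1(X)$. Its \emph{degree} is $d=c_1(X)^2$. By work of Gromov, McDuff,
Taubes and Ohta--Ono, $X$ is $\PxP$ or $\Blk$ with $0\le k\le 8$, and its form
is unique up to symplectomorphism \cite{McD1,McD2,OO,Sal}. So $X$ is determined
by its degree and, when $d=8$, by whether it is spin.

Vianna \cite{Via} constructed almost toric fibrations (ATFs) on every del Pezzo
surface, and obtained infinitely many almost toric base diagrams (ATBDs) from
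each one by \emph{mutation}. A mutation slides a node through the monotone
fibre. It keeps the symplectic manifold but changes the \emph{limit orbifold},
the toric orbifold whose moment polygon is the diagram without its nodes. Vianna
used this to find infinitely many monotone Lagrangian tori. The same diagrams
also display pinwheels, since one lies over the segment joining each singular
corner to the nearest node \cite{Sym,Ev}. This raises the problem of deciding
whether a del Pezzo surface can contain any pinwheel, or any disjoint collection
of pinwheels, that no diagram displays.

For $\CP^2$, Evans--Smith \cite{ES} proved that it cannot: there are at most
three disjoint pinwheels, and their numbers $p$ belong to a Markov triple. This
matches the classification of degenerations of $\CP^2$ by Hacking--Prokhorov
\cite{HP}. For the other nine surfaces, the Wahl singularities of algebraic
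degenerations were studied by Prokhorov \cite{Pr} and classified by
Urz\'ua--Z\'u\~niga \cite{UZ}, and these give examples of pinwheels. The
symplectic results that we know of concern special types \cite{SS,AH} or a single
chain of spheres \cite{LN}; see Section \ref{sec: relating}.

We solve the problem for all del Pezzo surfaces. It costs nothing to treat also
the Milnor fibres $B_{n,p,q}$ of the T-singularities $\frac{1}{np^2}(1,npq-1)$,
which we say have \emph{type} $(n,p,q)$. Pinwheels are the case $n=1$. An ATBD as
above is encoded by a lattice polygon $Q$, called a \emph{T-polygon}, whose edges
correspond to the corners of the diagram. We write $X(Q)$ for its total space
(Definition \ref{dfn: Tpolygon}).

\begin{thm} \label{thm: main}
Let $X$ be a del Pezzo surface, and let $(n_i,p_i,q_i)$, $1\le i\le s$, be
types with $s\ge1$ and $p_i\ge 2$. The following are equivalent.
\begin{enumerate}[label=(\alph*)]
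\item \label{it: a} The Milnor fibres $B_{n_i,p_i,q_i}$ embed symplectically and
disjointly in $X$.
\item \label{it: b} There is a T-polygon $Q$, with $X(Q)$ symplectomorphic to
$X$, which has $s$ distinct edges of types $(n_i',p_i,q_i)$ with $n_i'\ge n_i$.
\item \label{it: c} There is a normal projective surface with $-K$ ample, whose
singularities are exactly $s$ points of types $(n_i,p_i,q_i)$, and which has a
$\Q$-Gorenstein smoothing with general fibre diffeomorphic to $X$.
\end{enumerate}
\end{thm}

The polygons in \ref{it: b} are all obtained from any one of them by mutations
(Theorem \ref{thm: KNP}). So Vianna's construction accounts for every collection
of types. The implications \ref{it: b} $\Rightarrow$ \ref{it: c} $\Rightarrow$
\ref{it: a} are standard, and the content of the theorem is
\ref{it: a} $\Rightarrow$ \ref{it: b}. Counting nodes gives:

\begin{cor} \label{cor: count}
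If the $B_{n_i,p_i,q_i}$, $p_i\ge2$, embed disjointly in a del Pezzo surface of
degree $d$, then $n_1+\dots+n_s\le 12-d$. If equality holds, their types are
exactly those of the singularities of a toric surface with $-K$ ample.
\end{cor}

The proof also gives finer restrictions. Here is the simplest.

\begin{cor} \label{cor: RP2}
A del Pezzo surface contains two disjoint Lagrangian copies of $\RP^2$ if and
only if it has degree $2$. No del Pezzo surface contains three.
\end{cor}

To prove \ref{it: a} $\Rightarrow$ \ref{it: b} we run the construction of the
diagrams backwards. Collapsing the skeleta gives an orbifold, whose resolution
contains $s$ chains of spheres. We first show that these chains lie on a single
anticanonical cycle of pseudo-holomorphic spheres, which plays the part of the
boundary of the diagram. In algebraic geometry this step rests on vanishing
theorems. Here it follows from a count of point constraints, which turns out to
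be sharp for T-singularities.

The cycle determines a convex polygon with some marked rays, one mark for each
node that is not yet assigned to a corner. We then remove the marks one at a
time by an operation that we call a \emph{half mutation}. It corresponds to
sliding a node out from the monotone fibre, and it creates a new corner without
disturbing the old ones. When no marks are left, we have the polygon $Q$.

Like the theorem of Evans--Smith, Theorem \ref{thm: main} is about the types that
occur. We do not classify the embeddings up to isotopy.

The paper is laid out in the following way. Section \ref{sec: term} fixes
terminology. In Section \ref{sec: cycle} we construct the anticanonical cycle and
compare it with the boundary of a toric surface. Section \ref{sec: mutation},
which is purely combinatorial, introduces half mutations. In Section
\ref{sec: proof} we prove Theorem \ref{thm: main} and its corollaries. Section
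\ref{sec: relating} discusses earlier work and the ideas that we take from it.

\section{Terminology} \label{sec: term}

This section collects definitions and standard facts, for which we refer to
\cite{KSB,HP,Ev}.

\begin{dfn} \label{dfn: type}
A \emph{type} is a triple $(n,p,q)$ with $n,p\ge1$ and $q$ a residue modulo $p$,
coprime to $p$ and taken up to sign. For $p\ge2$ we represent $q$ by an integer
with $0<q<p$. The \emph{T-singularity} of this type is $\C^2/\Gamma$, where
$\Gamma$ is cyclic of order $np^2$ and acts with weights $(1,npq-1)$. Its Milnor
fibre is
\[
B_{n,p,q}=\Big\{xy=\prod_{k=1}^n(z^p-t_k)\Big\}\Big/\mu_p,
\qquad \zeta\cdot(x,y,z)=(\zeta x,\zeta^{-1}y,\zeta^qz),
\]
with the $t_k$ distinct and nonzero. We say that $B_{n,p,q}$ \emph{embeds} in $X$
if a neighbourhood of its skeleton embeds symplectically.
\end{dfn}

For $p=1$ the singularity is $A_{n-1}$, which is a smooth point if $n=1$. The
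manifold $B_{n,p,q}$ is Liouville, has fundamental group $\mu_p$, and has a
negative definite intersection form. Its canonical bundle is the flat bundle of a
faithful character, so $c_1$ generates the torsion subgroup $\Z/p$ of $H^2$. The
complement of the skeleton is the symplectization of the link. It is therefore
symplectomorphic to $(\C^2\setminus0)/\Gamma$, and we fix such an identification.

The singularity is toric, with cone spanned by $(0,1)$ and $(np^2,1-npq)$. Its
minimal resolution contains a chain of spheres $C_1,\dots,C_m$. Their \emph{log
discrepancies} $h_j>0$ are defined by $\big(K+\sum_j(1-h_j)C_j\big)\cdot C_k=0$
for all $k$. They are the values on the corresponding rays of the linear function
$(qx+py)/p$, so they lie in $\frac1p\Z$. If $p\ge2$, the first ray is $(1,0)$ and
$h_1=q/p$. By symmetry $h_m=(p-q)/p$. Hence
\begin{equation} \label{eq: ends}
h_1+h_m=1 \qquad\text{for } p\ge 2 .
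\end{equation}

\begin{dfn} \label{dfn: orbifold}
A \emph{T-orbifold} is a closed symplectic $4$-orbifold $Y$ with finitely many
singular points, each having a Darboux chart centred at a T-singularity. It is
\emph{monotone} if $[\omega]=c_1$ in real cohomology. Its \emph{smoothing}
$Y^{\sm}$ is the symplectic manifold obtained by replacing each singular point by
the skeleton of its Milnor fibre.
\end{dfn}

Conversely, if some Milnor fibres embed disjointly in $X$, then collapsing their
skeleta gives a T-orbifold $Y$ with $Y^{\sm}=X$. The links are rational homology
spheres, and both $[\omega]$ and $c_1$ vanish in the real cohomology of a Milnor
fibre. So $Y$ is monotone if and only if $Y^{\sm}$ is a del Pezzo surface. If $Y$
is a projective surface, then $Y^{\sm}$ is diffeomorphic to the general fibre of
any $\Q$-Gorenstein smoothing of $Y$.

\begin{dfn} \label{dfn: Tpolygon}
A \emph{T-segment} is a segment in $\R^2$, not on a line through the origin,
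whose endpoints are primitive lattice vectors and whose lattice length is a
multiple of its lattice height. Up to $GL(2,\Z)$ it joins $(0,1)$ to
$(0,1)+np\,(p,-q)$, and we say that it has type $(n,p,q)$. A \emph{T-polygon} is
a convex polygon $Q$, with the origin in its interior, whose edges are
T-segments. Let $Y_Q$ be the monotone toric orbifold with moment polygon
\[
P=\{u : \langle u,v\rangle\ge-1 \text{ for all } v\in Q\}.
\]
We put $X(Q)=Y_Q^{\sm}$.
\end{dfn}

An edge of $Q$ of type $(n,p,q)$ gives a corner of $P$ of the same type. Trading
each corner for $n$ nodes, on a cut pointing to the origin, gives an ATBD of
$X(Q)$ \cite{Sym,Ev}. Its limit orbifold in the sense of \cite{Via} is $Y_Q$. The
number of nodes is the Euler characteristic of $X(Q)$, so
\begin{equation} \label{eq: noether}
\sum_{\text{edges of }Q} n=12-d .
\end{equation}
A mutation of the diagram changes $Q$ by a combinatorial mutation in the sense of
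\cite{ACGK}.

\begin{thm}[\cite{KNP}] \label{thm: KNP}
Up to $GL(2,\Z)$ and mutation there are exactly ten T-polygons, one for each del
Pezzo surface $X(Q)$.
\end{thm}

We use Theorem \ref{thm: KNP} only to interpret Theorem \ref{thm: main}, and not
in its proof.

Finally, let $J$ be an almost complex structure on a closed $4$-manifold, with
canonical class $K$. We identify $H_2$ with $H^2$.

\begin{dfn}
A \emph{curve} is the image of a simple $J$-holomorphic map from a closed
connected Riemann surface. A \emph{$J$-divisor} is a finite, possibly empty, sum
of curves with positive integer multiplicities. A class is \emph{effective} if it
is represented by a $J$-divisor. For a class $A$ we put
\[
k(A)=\tfrac12(A^2-K\cdot A),\qquad g(A)=1+\tfrac12(A^2+K\cdot A),
\]
so that $k(A)=A^2+1-g(A)$.
\end{dfn}

Distinct curves intersect non-negatively. A curve $Z$ has $g(Z)\ge0$, with
equality if and only if it is an embedded sphere \cite{MS}.

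\section{Anticanonical cycles} \label{sec: cycle}

Throughout this section, $Y$ is a monotone T-orbifold with $s\ge1$ singular
points, all with $p_i\ge2$, and $d$ is the degree of $Y^{\sm}$.

\subsection{The resolution}

Choose a compatible almost complex structure $J$ on $Y$ that is standard in the
Darboux charts and generic outside them. Resolving the singularities in the
charts gives an almost complex manifold $(\tY,J)$. Let $C=\sum C_j$ be the sum of
the exceptional spheres of all $s$ chains, and put
\begin{equation} \label{eq: H}
H=-K-C+\sum_j h_jC_j .
\end{equation}

\begin{lem} \label{lem: resolution}
The structure $J$ is compatible with a symplectic form on $\tY$, and $\tY$ has
$b_1=0$ and $b^+=1$. We have $H^2=d$ and $H\cdot C_j=0$, while $H\cdot Z>0$ for
every other curve $Z$. Moreover, $k(-K-C)=d$.
\end{lem}

\begin{proof}
In each chart, replace the K\"ahler potential $|z|^2$ by $f(|z|^2)$, where $f$ is
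convex, zero near $0$, and equal to $t+\mathrm{const}$ for $t\ge\delta$. This
gives a smooth closed semipositive form $\omega'$ on $\tY$. Take a K\"ahler form
on the resolution of each chart which has a potential away from $C$, and cut off
that potential where $|z|^2>2\delta$. Adding a small multiple of the result to
$\omega'$ gives a symplectic form compatible with $J$.

Passing from $Y^{\sm}$ to $\tY$ replaces negative definite pieces with $b_1=0$ by
other such pieces, along rational homology spheres. So $b_1=0$ and $b^+=1$. The
classes $H$ and $[\omega']$ both vanish on the $C_j$ and restrict to $c_1$ on the
complement of $C$, so they are equal. Hence $H^2=\int_Y\omega^2=d$. A curve $Z$
other than the $C_j$ is not contained in the charts, so $\int_Z\omega'>0$.

Put $U=\sum h_jC_j$. Then $-K-C=H-U$ and $-2K-C=2H+C-2U$, so
\[
2k(-K-C)=2d-U\cdot(C-2U).
\]
By adjunction, $U\cdot C_j=(K+C)\cdot C_j$ equals $-2$ plus the number of
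neighbours of $C_j$ in its chain. A chain $C_1,\dots,C_m$ therefore contributes
$-(1-2h_1)-(1-2h_m)$ to $U\cdot(C-2U)$. This is zero by \eqref{eq: ends}.
\end{proof}

We will find curves with the following consequence of the wall-crossing formula
and Taubes' theorem.

\begin{thm}[\cite{KM,Ta,LL}] \label{thm: taubes}
Let $J$ be a compatible almost complex structure on a closed symplectic
$4$-manifold with $b_1=0$ and $b^+=1$. Let $A$ be an integral class such that
$k(A)\ge0$ and $K-A$ is not effective. Then $A$ is represented by a $J$-divisor
through any $k(A)$ given points.
\end{thm}

\subsection{Completing the chains to a cycle}

\begin{prp} \label{prp: cycle}
There is a cycle of $r\ge2$ embedded $J$-holomorphic spheres in $\tY$, with
normal crossings, which represents $-K$ and contains every $C_j$. It has a
component $Z$, not in $C$, whose neighbours are in $C$, such that one of the
following holds:
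\begin{enumerate}[label=(\roman*)]
\item \label{it: big} $Z^2=d-1$;
\item \label{it: fibre} $Z^2=0$, and at least $d$ components of the cycle are
homologous to $Z$.
\end{enumerate}
\end{prp}

\begin{proof}
Every curve other than the $C_j$ leaves the charts, so it is regular for our
generic $J$. The curves in a class $A$ with a given genus therefore form a
manifold of real dimension at most $2k(A)$. Choose $d$ generic points off $C$.
Then a curve $Z$ passes through at most $k(Z)$ of them.

The class $K-(-K-C)$ has product $-2d$ with $H$, so it is not effective. By
Lemma \ref{lem: resolution} and Theorem \ref{thm: taubes}, there is a $J$-divisor
$\Theta$ in the class $-K-C$ through the $d$ points. Let $Z_1,\dots,Z_t$ be its
distinct components that contain at least one of them. Then
\begin{equation} \label{eq: points}
k(Z_\alpha)\ge1,\qquad \sum_{\alpha} k(Z_\alpha)\ge d .
\end{equation}
The first inequality gives $Z_\alpha^2\ge0$, so each $Z_\alpha$ meets every curve
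non-negatively.

\begin{clm} \label{clm: sphere}
The curve $Z=Z_1$ is an embedded sphere with $(H-Z)\cdot Z\le1$. Either
$Z^2=d-1$, or $Z^2=0$, $t\ge d$ and all the $Z_\alpha$ are homologous.
\end{clm}

\begin{proof}
Put $M=\sum Z_\alpha$ and $R=(\Theta-M)+\sum h_jC_j$. Then $H=M+R$, and $R$ is a
nonempty sum of curves with positive coefficients. We have
\begin{equation} \label{eq: split}
d=H\cdot M+H\cdot R=M^2+R\cdot M+H\cdot R,
\end{equation}
where $R\cdot M\ge0$ and $H\cdot R\ge0$. If both were zero, we would have $R^2=0$
and $H\cdot R=0$. Since $b^+=1$ and $H^2>0$, this would force $R=0$ in homology.
That is impossible, as $R$ has positive symplectic area. Hence $M^2\le d-1$.

Again because $b^+=1$, two of the $Z_\alpha$ can be disjoint only if both have
square zero and their classes are proportional. So either $\bigcup Z_\alpha$ is
connected, or all the $Z_\alpha$ have square zero and proportional classes.

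In the first case $\sum_{\alpha<\beta}Z_\alpha\cdot Z_\beta\ge t-1$. By
\eqref{eq: points},
\[
d\le\sum_\alpha\big(Z_\alpha^2+1-g(Z_\alpha)\big)\le M^2-2(t-1)+t\le d+1-t .
\]
So $t=1$ and equality holds throughout. Thus $g(Z)=0$ and $Z^2=d-1$. Now
\eqref{eq: split} gives $(H-Z)\cdot Z=R\cdot M\le1$.

In the second case \eqref{eq: points} gives $g(Z_\alpha)=0$, $k(Z_\alpha)=1$ and
$t\ge d$. The classes are proportional and all have $K\cdot Z_\alpha=-2$, so they
are equal. By \eqref{eq: split}, $t\,H\cdot Z\le d$. Hence
$(H-Z)\cdot Z=H\cdot Z\le1$.
\end{proof}

By adjunction and Claim \ref{clm: sphere},
\[
(\Theta-Z)\cdot Z+C\cdot Z=2,\qquad (\Theta-Z)\cdot Z+\sum h_j\,C_j\cdot Z\le1 .
\]
The numbers $(\Theta-Z)\cdot Z$ and $C_j\cdot Z$ are non-negative integers, and
$h_j>0$. It follows that
\begin{equation} \label{eq: meets}
(\Theta-Z)\cdot Z=0,\qquad C\cdot Z=2 .
\end{equation}

Since $Z^2\ge0$, automatic transversality \cite{HLS} shows that $Z$ moves in a
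family of embedded spheres whose evaluation map is a submersion. Replace one copy
of $Z$ in $\Theta$ by a generic member of this family, and call that member $Z$
from now on. Then $Z$ has multiplicity one in $\Theta$, is transverse to $C$, and
avoids the nodes of $C$.

Consider the $J$-divisor $\Delta=\Theta+C$, which represents $-K$. By
\eqref{eq: meets}, $Z$ meets $\Delta-Z$ in two points. They lie on components of
$C$ that do not occur in $\Theta$, and so have multiplicity one in $\Delta$.

\begin{clm} \label{clm: walk}
The connected component of $\Delta$ that contains $Z$ is a cycle $\Sigma$ of
embedded spheres, each of multiplicity one.
\end{clm}

\begin{proof}
If a curve $A$ has multiplicity one in $\Delta$, then
\begin{equation} \label{eq: walk}
(\Delta-A)\cdot A=2-2g(A),
\end{equation}
and every component of $\Delta-A$ contributes non-negatively to the left side.
Put $A_0=Z$, and let $A_1$ be a component of $C$ that meets $Z$. If
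$A_1\cdot Z=2$, then \eqref{eq: walk} shows that $A_1$ meets nothing else, and we
are done.

Otherwise, suppose that $A_i$ has multiplicity one and $A_i\cdot A_{i-1}=1$. By
\eqref{eq: walk}, $A_i$ is an embedded sphere and meets exactly one further
component $A_{i+1}$. This component has multiplicity one, and
$A_i\cdot A_{i+1}=1$. It is not among $A_1,\dots,A_{i-1}$, whose two
intersections are already accounted for. So the sequence returns to $A_0$.
\end{proof}

The cycle $\Sigma$ has normal crossings. Indeed, a triple point could occur only
if it had three components, and it would then be a node of $C$ lying on $Z$.

It remains to show that $\Sigma=\Delta$. Adjunction gives
$k(K+\Sigma)=\frac12(K+\Sigma)\cdot\Sigma=0$, and $-\Sigma$ is not effective. By
Theorem \ref{thm: taubes}, $K+\Sigma$ is effective. Its negative is represented
by the $J$-divisor $\Delta-\Sigma$. That divisor therefore has zero area, and so
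is empty.
\end{proof}

\subsection{A toric model}

We now compare the cycle with the boundary of a toric surface. We set aside the
case $r=2$, $Z^2=0$ until Section \ref{subsec: polygon}.

Blow up a node of the cycle on $Z$, and continue at the newly created node on the
proper transform of $Z$, until that proper transform has square zero. If the
resulting cycle has only three components, blow up also the node that is not on
$Z$. All these points lie over $C$, where $J$ is integrable. We obtain an almost
complex manifold $(\hY,J)$ with a compatible symplectic form, and an
anticanonical cycle $D_0,D_1,\dots,D_l$ with $l\ge3$. Here $D_0$ is the proper
transform of $Z$, and $D_0^2=0$.

\begin{prp} \label{prp: toric}
The manifold $\hY$ is simply connected. There are a smooth complete toric surface
$T$, with counterclockwise rays $\nu_0,\dots,\nu_l$ and boundary curves
$\overline{D}_0,\dots,\overline{D}_l$, integers $m_j\ge0$, and an orthogonal
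decomposition
\[
H_2(\hY;\Z)=H_2(T;\Z)\oplus\bigoplus_{j}\bigoplus_{a=1}^{m_j}\Z e_{j,a},
\qquad e_{j,a}^2=-1,
\]
such that $D_j=\overline{D}_j-\sum_ae_{j,a}$. The rays with $m_j>0$ lie in a
closed half-plane.
\end{prp}

\begin{proof}
Let $F$ be the class of $D_0$. It meets every curve non-negatively. By McDuff's
theorem \cite{McD1}, a closed symplectic $4$-manifold containing an embedded
symplectic sphere of square zero is a blowup of a sphere bundle with that sphere
as a fibre. As $b_1=0$, the base is a sphere. So $\hY$ is simply connected, and
$F^\perp$ is spanned by $F$ and the classes $E_1,\dots,E_N$ of the blowups.

Call a class $e$ \emph{vertical} if $e\cdot F=0$, and \emph{exceptional} if
$e^2=K\cdot e=-1$. The vertical exceptional classes are the $E_a$ and the
$F-E_a$. They are effective by Theorem \ref{thm: taubes}, because
$(K-e)\cdot F=-2$. A vertical class with $g\ge0$ and negative product with $K$ is
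either exceptional or equal to $F$. In the cycle, $\sigma=D_1$ and $\sigma'=D_l$
have product $1$ with $F$, and the other components are vertical.

We now imitate a sequence of blowdowns in the lattice $\Lambda=H_2(\hY;\Z)$. To
\emph{contract} a curve whose class $e$ is vertical and exceptional means the
following. We discard that curve, replace $\Lambda$ by $e^\perp$, and replace the
class $A$ of each remaining curve by its projection $A+(A\cdot e)e$. Since
$A\cdot e\ge0$, three properties of the remaining curves are preserved: distinct
ones meet non-negatively, $g\ge0$, and the symplectic area is positive. The
projections of the remaining components of the cycle add up to the projection of
$-K$.

\begin{clm} \label{clm: contract}
If the current lattice has rank greater than $2$, we can contract a curve in such
a way that the cycle keeps at least four components.
\end{clm}

\begin{proof}
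The classes contracted so far are pairwise orthogonal, so they involve distinct
indices $a$. For an unused index, $E_a$ lies in the current lattice. Let $e$ be
any vertical exceptional class in the current lattice. Projecting a $J$-divisor
that represents it, we write $e$ as a sum of classes of remaining curves, all
vertical. One of these has negative product with $K$. It is not $F$, since then
$e-F$ would have non-negative area, whereas $F-e$ has positive area. So it is
exceptional, and we can contract it.

This could shorten the cycle too much only if the cycle is
$D_0,\sigma,D,\sigma'$ with $D$ exceptional. In that case take $e=F-D$. Since
$e\cdot\sigma=0$ and $D\cdot\sigma=1$, the curve $D$ does not occur in the sum,
and we contract a different curve.
\end{proof}

Each contraction is of one of two kinds. If the contracted curve belongs to the
cycle, its two neighbours become adjacent. If not, its class has product $1$ with
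$-K$, so it meets exactly one component of the cycle, once. That component is not
$D_0$.

When the lattice has rank $2$, the vertical components of the cycle are multiples
of $F$. The one after $\sigma$ therefore equals $F$, and so it meets $\sigma'$.
Thus the cycle is $F,\sigma,F,\sigma'$ with $\sigma\cdot\sigma'=0$. These are the
classes of the boundary curves of a Hirzebruch surface, in which the rays of
$\sigma$ and $\sigma'$ are opposite.

Now undo the contractions. For one of the first kind, blow up the corresponding
corner of the toric surface. For one of the second kind, add a class $e_{j,a}$
and subtract it from $D_j$. This gives the required decomposition. No corner on
$D_0$ is blown up, so $\nu_0$ is the only ray in one of the open half-planes
bounded by $\nu_1=-\nu_l$. Since $m_0=0$, the last assertion follows.
\end{proof}

\section{Half mutations and marked polygons} \label{sec: mutation}

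Let $Q\subset\R^2$ be a compact convex polygon with the origin in its interior and
with vertices on rational rays. Let $h$ be the positively homogeneous function
equal to $1$ on $\partial Q$. For a primitive vector $\nu$, let $\ell^-$ and
$\ell^+$ be the linear functions that agree with $h$ just before and just after
$\nu$, going counterclockwise. Define the \emph{bend} $\kappa(\nu)\ge0$ by
\[
\ell^+-\ell^-=\kappa(\nu)\det(\nu,\cdot\,).
\]
It is positive exactly on the rays through vertices. Let
\[
S_\nu(x)=x+\det(\nu,x)\,\nu
\]
be the shear along $\nu$. Applying $S_\nu$ to the part of $\partial Q$ just after
$\nu$ replaces $\ell^+$ by $\ell^+\circ S_\nu^{-1}$. This lowers $\kappa(\nu)$ by
$h(\nu)$.

\begin{dfn} \label{dfn: marked}
A \emph{marked polygon} consists of a polygon $Q$ as above, a finite multiset of
primitive vectors called \emph{marks}, and a nonempty finite set
$V\subset\partial Q$ of primitive lattice points. Write $m(\nu)$ for the
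multiplicity of $\nu$ as a mark, and put $\eps(\nu)=\kappa(\nu)-m(\nu)h(\nu)$. We
require:
\begin{enumerate}[label=(M\arabic*)]
\item \label{M1} the marks lie in a closed half-plane bounded by a line through
the origin;
\item \label{M2} $\eps\ge0$, and $\eps(\nu)=0$ for $\nu\notin V$;
\item \label{M3} each of the \emph{arcs} into which $V$ cuts $\partial Q$ unfolds
to a T-segment.
\end{enumerate}
To \emph{unfold} an arc, go through the marked rays $\nu$ that cross its interior
from last to first, and apply $S_\nu^{m(\nu)}$ to the part of the arc after
$\nu$. By \ref{M2} the result is straight. Its type is the \emph{type} of the
arc.
\end{dfn}

We keep track of three further features. The \emph{degree} of a marked polygon is
$\sum_{v\in V}\eps(v)$. Two arcs are \emph{separated} if each of the two closed
portions of $\partial Q$ between them contains a point $v\in V$ with
$\eps(v)>0$. Let $\Z_{(2)}$ be the ring of rationals with odd denominator. A
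marked polygon is \emph{even} if $h(\Z^2)\subset\Z_{(2)}$ and the reduction of $h$
modulo $2$ is a homomorphism $\chi\colon\Z^2\to\Z/2$ that vanishes on the marks.

\begin{dfn} \label{dfn: half}
Suppose that there is at least one mark. By \ref{M1}, there is a mark $\nu$ such
that the open half-plane where $w=\det(\nu,\cdot\,)$ is positive contains no
marks. Let $v$ be a vertex of $Q$ at which $w$ is maximal. It is unmarked, so
$v\in V$ by \ref{M2}, and $p=w(v)$ is a positive integer. The \emph{half
mutation} at $\nu$ consists of the following steps:
\begin{itemize}
\item apply $S_\nu$ to the part of $\partial Q$ from the ray $\nu$ to $v$,
together with its points of $V$;
\item insert the segment from $S_\nu v=v+p\nu$ to $v$, with both ends in $V$;
\item delete one copy of the mark $\nu$.
\end{itemize}
\end{dfn}

A half mutation lengthens each slice $Q\cap\{w=t\}$, $t>0$, by $t\nu$. A full
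mutation would also shorten the slices with $t<0$.

\begin{lem} \label{lem: half}
A half mutation produces a marked polygon of the same degree. It keeps the types
of the old arcs and adds one new arc. Separated arcs remain separated. The new
marked polygon is even if and only if the old one is.
\end{lem}

\begin{proof}
Write $S=S_\nu$. The new polygon is defined by the function $h'$ that equals
$h\circ S^{-1}$ between the rays $\nu$ and $Sv$, equals $w/p$ between $Sv$ and
$v$, and equals $h$ elsewhere. The remaining marks lie in the last region.

At $\nu$, the bend drops by $h(\nu)$ and the multiplicity drops by $1$, so
$\eps(\nu)$ is unchanged. Bends on the rays strictly between $\nu$ and $v$ are
carried along by $S$. Now let $\ell^\pm$ be the linear functions of $h$ at $v$.
Since $w/p\le h$, with equality at $v$, we have
\[
w/p-\ell^-=\kappa_1\det(v,\cdot\,),\qquad \ell^+-w/p=\kappa_2\det(v,\cdot\,),
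\]
where $\kappa_1,\kappa_2\ge0$ and $\kappa_1+\kappa_2=\kappa(v)$. As $w\circ S=w$,
the new bends at $Sv$ and $v$ are $\kappa_1$ and $\kappa_2$. So all bends of $h'$
are non-negative, and the new polygon is convex. This also proves \ref{M2} and
the assertions about degree and separation. Condition \ref{M1} is clear.

The new arc has primitive endpoints, and its height and length both equal $p$. So
it is a T-segment. The arcs lying between $\nu$ and $v$ have no interior marks
and are moved by $S\in SL(2,\Z)$. If $\nu$ crosses the interior of an arc, then
that arc ends at or before $v$, so $\nu$ is its last mark. On that arc we have
performed the first step of its unfolding. The other arcs are unchanged. This
proves \ref{M3} and the assertion about types.

Suppose that the old polygon is even. Then $\chi(\nu)=0$ and $\chi(v)=1$, so
$\chi$ is $w$ modulo $2$. Hence $p$ is odd and $\chi\circ S=\chi$, and $h'$
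reduces to $\chi$ on each of the three regions.

Conversely, suppose that the new polygon is even, with homomorphism $\chi$. The
lattice points between the rays $Sv$ and $v$ generate $\Z^2$, and $h'=w/p$ on
them. Hence $p$ is odd and $\chi$ is $w$ modulo $2$. So $\chi(\nu)=0$ and
$\chi\circ S=\chi$, and $h$ reduces to $\chi$.
\end{proof}

\begin{prp} \label{prp: flatten}
Suppose that a marked polygon of degree $d$ has $s$ pairwise separated arcs, of
types $(n_i,p_i,q_i)$. Then there is a T-polygon $Q$, with $X(Q)$ of degree $d$,
which has $s$ distinct edges of types $(n_i',p_i,q_i)$ with $n_i'\ge n_i$.
Regarded as a marked polygon without marks, $Q$ is even if and only if the given
marked polygon is.
\end{prp}

\begin{proof}
Perform half mutations until no marks remain, and call the result $Q$. Then
$\eps=\kappa$, so every vertex of $Q$ is in $V$. Each edge is a union of arcs,
which are T-segments of the same height $p$. So the edge is a T-segment.

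The shear along the direction of an edge translates the line of that edge by $p$
lattice steps. Hence the edge has the same $(p,q)$ as each of its arcs, and its
number $n$ is the sum of theirs. Separated arcs lie on different edges.

Finally, $\kappa(v)$ is the lattice length of the edge of the moment polygon $P$
dual to $v$. So the degree of the marked polygon is the lattice perimeter of $P$.
This is $c_1(Y_Q)^2$, the degree of $X(Q)$.
\end{proof}

\begin{exm}
Take the triangle with vertices $(0,1)$, $(-\frac{10}3,-\frac23)$ and
$(\frac2{15},-\frac2{15})$, with $V=\{(0,1)\}$ and marks $(-5,-1)$ and $(1,-1)$.
Its single arc has type $(1,2,1)$. The half mutation at $(1,-1)$ creates the
vertex $(1,0)$. The half mutation at $(-5,-1)$ then creates the vertex $(-4,-1)$.
We end with the triangle with vertices $(0,1)$, $(-4,-1)$ and $(1,0)$, whose
orbifold is $\CP(1,1,4)$. This is what the proof below produces from
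$\RP^2\subset\CP^2$.
\end{exm}

\section{The pinwheels of a del Pezzo surface} \label{sec: proof}

\subsection{From the cycle to a T-polygon} \label{subsec: polygon}

\begin{thm} \label{thm: polygon}
Let $Y$ be a monotone T-orbifold with $s\ge1$ singular points, of types
$(n_i,p_i,q_i)$ with $p_i\ge2$. Then there is a T-polygon $Q$, with $X(Q)$
symplectomorphic to $Y^{\sm}$, which has $s$ distinct edges of types
$(n_i',p_i,q_i)$ with $n_i'\ge n_i$.
\end{thm}

\begin{proof}
Take the cycle of Proposition \ref{prp: cycle}. By \eqref{eq: H}, the class $H$
is a combination of its components. The coefficient is the log discrepancy for a
component of $C$, and $1$ for any other component.

First suppose that $r=2$ and $Z^2=0$. Then $C$ is a single sphere, with log
discrepancy $\frac12$ by \eqref{eq: ends}. So the only singular point has type
$(1,2,1)$, and $d=H\cdot Z=1$. The triangle with vertices $(-5,-1)$, $(3,-1)$ and
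$(-1,3)$ is a T-polygon whose edges have $(n,p)=(8,1)$, $(2,2)$ and $(1,4)$. It
has degree $1$ by \eqref{eq: noether}, so it will do.

In all other cases we use Proposition \ref{prp: toric}. Pull $H$ back to $\hY$
and write it as $\sum_jh_jD_j$, now indexing the coefficients by the new cycle.
The coefficient of a curve created by blowing up a node is the sum of the
coefficients at that node, so all $h_j$ are positive. Let $h$ be the function
that is linear on the cones of the fan of $T$ and has $h(\nu_j)=h_j$. Give
$\nu_j$ multiplicity $m_j$ as a mark. Let $V$ consist of the $\nu_j$ for which
$D_j$ does not lie over $C$. These have $h_j=1$, and they include $\nu_0$.

\begin{clm} \label{clm: marked}
These data make $\{h\le1\}$ a marked polygon of degree $d$. It has $s$ pairwise
separated arcs of types $(n_i,p_i,q_i)$.
\end{clm}

\begin{proof}
We have $\nu_{j-1}+\nu_{j+1}=-\overline{D}_j^2\nu_j$ and
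$D_j^2=\overline{D}_j^2-m_j$. Hence
\[
\eps(\nu_j)=h_{j-1}+h_{j+1}+\overline{D}_j^2h_j-m_jh_j=H\cdot D_j .
\]
By Lemma \ref{lem: resolution}, this is positive for $\nu_j\in V$ and zero
otherwise. In particular all bends are non-negative, so $h$ is convex. This
proves \ref{M2}, and shows that any two arcs are separated. The degree is
$\sum_jh_j\,H\cdot D_j=H^2=d$. Condition \ref{M1} is part of Proposition
\ref{prp: toric}.

The $s$ chains are disjoint, and only points over $C$ were blown up. So the rays
crossing the interior of an arc are either absent, or are those of the curves
lying over one chain. In the first case the endpoints of the arc form a basis of
$\Z^2$, so the arc is a T-segment with $n=p=1$.

In the second case, unfolding replaces the $\nu_j$ along the arc by vectors
$\nu_j'$ with $\det(\nu_j',\nu_{j+1}')=1$. For interior $j$ they satisfy
\[
\nu_{j-1}'+\nu_{j+1}'=(m_j-\overline{D}_j^2)\,\nu_j'=-D_j^2\,\nu_j' .
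\]
They therefore define a toric resolution of the cone over the unfolded segment,
whose exceptional curves have the self-intersections $D_j^2$. Undoing the blowups
of nodes leaves the chain of one of the singular points of $Y$. A toric surface
singularity is determined by its chain, so the unfolded segment has the type of
that point. This proves \ref{M3}.
\end{proof}

Proposition \ref{prp: flatten} now gives a T-polygon $Q$ with the required edges,
such that $X(Q)$ has degree $d$. It remains to distinguish $\PxP$ from $\BlI$.

\begin{clm} \label{clm: spin}
The manifold $Y^{\sm}$ is spin if and only if the marked polygon of Claim
\ref{clm: marked} is even. Likewise, $X(Q)$ is spin if and only if $Q$ is even.
\end{clm}

\begin{proof}
Suppose that some $p_i$ is even. Then $c_1(B_{n_i,p_i,q_i})$ is not divisible by
$2$, so $Y^{\sm}$ is not spin. Also $h$ takes the value $q_i/p_i\notin\Z_{(2)}$,
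so the marked polygon is not even.

Now suppose that all $p_i$ are odd, so that all $h_j$ lie in $\Z_{(2)}$. Let $W$
be the complement in $Y$ of small open balls around the singular points. It is a
submanifold of both $Y^{\sm}$ and $\hY$. With coefficients in $\Z_{(2)}$ or
$\Z/2$, the pieces glued to $W$ have $H^1=0$. So $H^2(W,\partial W)$ injects into
both $H^2(Y^{\sm})$ and $H^2(\hY)$.

With coefficients in $\Z_{(2)}$, the class $c_1(Y^{\sm})$ vanishes on the Milnor
fibres. It therefore comes from a class in $H^2(W,\partial W;\Z_{(2)})$. The image
of that class in the torsion-free group $H^2(\hY;\Z_{(2)})$ vanishes on the
curves over $C$ and restricts to $c_1$ on $W$, so it is $H$. Hence $Y^{\sm}$ is
spin if and only if $H\equiv0$ modulo $2$.

By Proposition \ref{prp: toric},
\[
H=\sum_jh_j\overline{D}_j-\sum_{j,a}h_je_{j,a}.
\]
The first sum vanishes modulo $2$ if and only if some homomorphism
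$\chi\colon\Z^2\to\Z/2$ has $\chi(\nu_j)\equiv h_j$ for all $j$. Since the fan is
smooth, this says that $h\equiv\chi$ on $\Z^2$. The second sum vanishes modulo
$2$ if and only if $h\equiv0$ on the marks. Together these say that the marked
polygon is even.

The same argument applies to $Y_Q$ and its toric resolution, with no marks. It
did not use the assumption $p_i\ge2$.
\end{proof}

By Proposition \ref{prp: flatten} and Claim \ref{clm: spin}, $X(Q)$ is spin if
and only if $Y^{\sm}$ is. These del Pezzo surfaces have the same degree, so they
are symplectomorphic.
\end{proof}

\subsection{Proof of Theorem \ref{thm: main}}

For \ref{it: a} $\Rightarrow$ \ref{it: b}, collapse the skeleta and apply Theorem
\ref{thm: polygon} to the resulting monotone T-orbifold.

For \ref{it: b} $\Rightarrow$ \ref{it: c} we use \cite[Proposition~3.1]{HP}. It
states that a projective surface with log canonical singularities and $-K$ big
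has no local-to-global obstructions to deformations. Regard $Y_Q$ as a projective
toric surface. Its $i$-th selected singular point is $\{xy=z^{n_i'p_i}\}/\mu_{p_i}$.
Deform it to
\[
\Big\{xy=z^{n_ip_i}\prod_{k=1}^{n_i'-n_i}(z^{p_i}-t_k)\Big\}\Big/\mu_{p_i},
\]
with the $t_k$ small, distinct and nonzero. This has one singular point, of type
$(n_i,p_i,q_i)$. Smooth all the other singular points. These local
$\Q$-Gorenstein deformations globalise, and $-K$ remains ample. Smoothing the
remaining singular points as well gives a $\Q$-Gorenstein smoothing of $Y_Q$,
which is diffeomorphic to $X(Q)$.

For \ref{it: c} $\Rightarrow$ \ref{it: a}, give the surface an orbifold K\"ahler
form in the class $c_1$. By the equivariant Darboux theorem it is a monotone
T-orbifold $Y$. Then $Y^{\sm}$ is a del Pezzo surface containing the Milnor
fibres disjointly. It is diffeomorphic to $X$, and hence symplectomorphic to $X$.
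\qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor: count}]
Take $Q$ as in Theorem \ref{thm: main}\ref{it: b}. By \eqref{eq: noether},
$\sum n_i\le\sum n_i'\le12-d$. If equality holds, then $n_i'=n_i$ and $Q$ has no
other edges. So $Y_Q$ has exactly the given singularities.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: RP2}]
The triangle with vertices $(-4,-1)$, $(4,-1)$ and $(0,1)$ is a T-polygon of
degree $2$ with two edges of type $(1,2,1)$. This gives two disjoint copies of
$\RP^2$ in degree $2$.

Conversely, take $s\ge2$ disjoint copies, and consider the cycle of Proposition
\ref{prp: cycle}. The divisor $C$ consists of $s$ disjoint spheres, each with
coefficient $\frac12$ in $H$. They cut the rest of the cycle into $s$ gaps. The
numbers $H\cdot A$, for the components $A$ in the gaps, are positive and add up
to $H^2=d$.

If a gap has one component $A$, then $H\cdot A=A^2+1$ is an integer. If it has
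more, its two end components have $H\cdot A\in\frac12+\Z$. So each gap
contributes at least $1$. Hence $s\le d$, and
\[
Z^2+1=H\cdot Z\le d-(s-1).
\]
This excludes case \ref{it: big} of Proposition \ref{prp: cycle}. In case
\ref{it: fibre}, at least $d$ components meet a given neighbour of $Z$, so
$d\le2$. Therefore $s=d=2$.
\end{proof}

\section{Relating to other works} \label{sec: relating}

\subsection{Evans--Smith}

For $\CP^2$, equation \eqref{eq: noether} shows that every T-polygon is a triangle
whose three edges have $n=1$. By \cite[Section~4]{Via}, their heights satisfy
\[
p_1^2+p_2^2+p_3^2=3p_1p_2p_3 .
\]
So Theorem \ref{thm: main} recovers the result of \cite{ES}. The strategy of
collapsing the pinwheels and studying pseudo-holomorphic curves in the resulting
orbifold is due to Evans--Smith. They work with the orbifold adjunction formula
in a rational homology projective plane. Rulings of the resolution, like the one
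in Proposition \ref{prp: toric}, were used for $\CP^2$ in \cite{ABEHS}.

\subsection{Hacking--Prokhorov and Urz\'ua--Z\'u\~niga}

Proposition \ref{prp: cycle} is modelled on the log canonical anticanonical
divisors found in \cite{HP,Pr}. The equality $k(-K-C)=d$ is the counterpart of
the formula $\dim|-K|=K^2$ for del Pezzo surfaces with T-singularities. The
algebraic version of the bound in Corollary \ref{cor: count} is in \cite{Pr}.

Urz\'ua--Z\'u\~niga \cite{UZ} classify the Wahl singularities that appear on
degenerations of del Pezzo surfaces. In degree at most $4$ every type appears,
and Schmitz \cite{Sch} has given an almost toric construction of the
corresponding pinwheels. Theorem \ref{thm: main} shows that the algebraic
classification is also the symplectic one, in every degree and for collections of
any size. Toric degenerations of singular del Pezzo surfaces are studied in
\cite{UZ,Co}, and we do not claim the equivalence of \ref{it: b} and \ref{it: c}
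as new.

\subsection{Li--Ning and Li--Mak}

Li--Ning \cite{LN} deform symplectic rational surfaces with a connected divisor
of log Kodaira dimension $-\infty$ to K\"ahler pairs. The resolution of a single
pinwheel is a pair of this kind, so their work is the closest that we know to the
case $s=1$ of \ref{it: a} $\Rightarrow$ \ref{it: c}. For $s\ge2$ the divisor $C$
is disconnected.

Toric models of anticanonical cycles come from Gross--Hacking--Keel \cite{GHK},
and their symplectic theory from Li--Mak \cite{LM}. We proved Proposition
\ref{prp: toric} directly because we need the marks to lie in a half-plane.

\subsection{Adaloglou--Hauber and Shevchishin--Smirnov}

Shevchishin--Smirnov \cite{SS} study Lagrangian projective planes, and
Adaloglou--Hauber \cite{AH} study pinwheels $L_{p,1}$, in certain rational
surfaces. Both allow symplectic forms that are not monotone. Our argument does
not cover such forms, because it needs $H$ to be positive on curves.

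Adaloglou--Bargall\'o i G\'omez--Hauber \cite{ABH} have recently studied the
nearby Lagrangian conjecture for pinwheels. Together with Theorem
\ref{thm: main}, their work suggests:

\begin{qu}
Is every collection of disjoint pinwheels in a del Pezzo surface carried by a
symplectomorphism to one that lies over the cuts of an ATBD?
\end{qu}

\end{document}
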